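\documentclass[11pt]{amsart}
\usepackage[left=3cm,top=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{col}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{pr}{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\M{\mathcal{M}}
\def\G{\mathcal{G}}
\def\Ent{\operatorname{Ent}}
\def\norm#1{\|#1\|}

\begin{document}

\title{Asymptotic stability of Kawasaki dynamics at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kawasaki dynamics, Ising model, free energy, mating operator, phase separation, asymptotic stability}
\subjclass[2020]{Primary 60K35; Secondary 82C20, 82C26}

\begin{abstract}
We study reversible Kawasaki dynamics on $\Z^d$ with finitely many species and an arbitrary finite-range interaction. For every translation-invariant ergodic initial law, the free energy is shown to decrease to the least value compatible with the initial densities. No mixing, monotonicity or gradient condition is assumed. It follows that the conservative Ising dynamics converges in every dimension and at every temperature. Inside the coexistence region its limit is the mixture of the two phases given by the lever rule. At low temperature we also obtain a one-sided form of the $t^{1/3}$ coarsening law.
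\end{abstract}
\maketitle

\section{Introduction}

Kawasaki dynamics \cite{Ka} is the basic microscopic model of an alloy or a lattice gas at a fixed temperature. Neighbouring particles exchange their positions at rates which satisfy detailed balance, and the amount of each species is conserved. Suppose that the infinite system starts from a homogeneous state, for instance from independent spins, as after a sudden cooling. Thermodynamics predicts that it approaches the equilibrium with the same composition. If no pure phase has this composition, the system should separate into coexisting phases, in proportions fixed by the conservation law. In this paper we ask whether the dynamics really behaves in this way.

Holley \cite{Ho} and Georgii \cite{G1} showed that the free energy of a translation-invariant state does not increase, and that translation-invariant stationary states are canonical Gibbs measures. These are mixtures of Gibbs measures with arbitrary chemical potentials, and infinitely many such mixtures have the same density. Ergodicity can be lost in a weak limit. Thus these results do not exclude that the system forms growing regions with different chemical potentials, and that its free energy stays above the minimum for ever.

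Without interaction the model is the symmetric exclusion process. There the problem is solved by duality \cite[Chapter~VIII]{Li}, and rates of convergence were found by Bertini, Cancrini and Posta \cite{BCP}. Analogous results for one-dimensional asymmetric exclusion \cite{An,Mo,BM} rely on monotonicity. Interacting gases have in general neither property. For them, relaxation in $L^2$ of the equilibrium measure \cite{CCR} and the hydrodynamic limit \cite{VY} were established under mixing conditions which exclude phase transitions. To our knowledge, convergence from ergodic initial laws was not known for the Ising model in dimension $d\ge2$ at any finite temperature.

Our approach has a parallel in population dynamics. Rudnicki and Zwole\'nski \cite{RZ} studied a random mating equation which also has a continuum of stationary solutions. In their model the mean trait of an offspring is the average of the traits of its parents. They proved that the mating operator has only one fixed point with a given mean, so that the conserved mean determines the $\omega$-limit set. We show that an operator of this kind is hidden in Kawasaki dynamics. The individuals are small blocks of the lattice, and the population consists of all blocks in a cube of side $L$. At suitable times $t$ one can take $L$ slightly larger than $\sqrt t$ so that two things hold together: the population still has the initial mean, and it is almost in equilibrium under random mating. It is then identified by its mean. The Wasserstein contraction which gives uniqueness in \cite{RZ} is not available for our kernel, and we use detailed balance in its place.

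Our main result states that, for every finite-range interaction and every ergodic initial law, the free energy converges to its minimum at the initial composition. Hence the law of the process converges whenever the minimizer is unique. This covers all one-dimensional models, all models at high temperature, and the Ising ferromagnet in every dimension, at every temperature and magnetization. We also prove that in the cold Ising model the excess free energy cannot be $o(t^{-1/3})$.

Several of our tools are borrowed. The comparison of distant blocks is a form of the two-blocks estimate of Guo, Papanicolaou and Varadhan \cite{GPV}, which Rezakhanlou \cite{Re} used in the presence of phase transitions. Lemma~\ref{l:long} is a version of the long jump estimate of Spohn and Yau \cite{SY}, and its proof adapts an idea used for site disorder by Quastel \cite{Qu}. Lemma~\ref{l:mean} uses the time reversal argument of Lyons and Zheng \cite{LZ}. Fixed points of reversible quadratic systems are studied in \cite{CS}. The coarsening bound follows the strategy of Kohn and Otto \cite{KO} for the Cahn--Hilliard equation.

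Section~\ref{s:model} describes the model. Section~\ref{s:proc} contains three estimates for the process. In Section~\ref{s:mating} we introduce the mating operator and find its equilibria. The theorems and examples are given in Section~\ref{s:as}, and the last section lists some open questions.

\section{Lattice gas model}\label{s:model}

\subsection{Configurations and energy}
Let $S$ be a finite set of species and let $\Omega=S^{\Z^d}$, $d\ge1$. We write $|x|$ for the maximum norm, $\Lambda_\ell=\{0,\dots,\ell-1\}^d$, and $(\tau_x\eta)(y)=\eta(x+y)$. The interaction, with the inverse temperature included, is a function $U\colon\Omega\to\R$ which depends only on the spins $\eta(x)$ with $|x|\le r$, where $r\ge 1$. The formal Hamiltonian is $H=\sum_zU\circ\tau_z$. Let $\eta^{xy}$ be the configuration $\eta$ with the spins at $x$ and $y$ exchanged. The corresponding change of energy is
\[
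\Delta_{xy}H(\eta)=\sum_z\big[U(\tau_z\eta^{xy})-U(\tau_z\eta)\big].
\]
We fix $A\ge1$ such that $|\Delta_{xy}H|\le\log A$ for all $x,y$.

\subsection{Exchange of particles}
To every nearest-neighbour bond $b=\{x,y\}$ we assign a strictly positive rate $c_b(\eta)$ which depends on finitely many spins. We assume that
\begin{equation}\label{db}
c_{b+z}(\eta)=c_b(\tau_z\eta),\qquad c_b(\eta)=c_b(\eta^b)\,e^{-\Delta_bH(\eta)}.
\end{equation}
An example is $c_b=\min\{1,e^{-\Delta_bH}\}$. \emph{Kawasaki dynamics} is the Markov process $(\eta_t)_{t\ge0}$ with the generator
\[
\mathcal Lg(\eta)=\sum_bc_b(\eta)\big[g(\eta^b)-g(\eta)\big]
\]
(see \cite[Chapter~I]{Li}). If $\eta_0$ has law $\mu$, then $\mu_t$ denotes the law of $\eta_t$. The letter $C$ stands for constants which depend only on $d$, $S$, $U$ and the rates. Any further dependence is shown by a subscript.

\subsection{Free energy and equilibrium states}\label{ss:fe}
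Let $\M$ be the set of translation-invariant probability measures on $\Omega$. It is compact in the weak topology. The \emph{composition} of $\mu\in\M$ is the probability vector $\rho$ with $\rho_a=\mu(\eta(0)=a)$, $a\in S$. The measures with composition $\rho$ form a closed set $\M_\rho$.

We write $\Ent$ for Shannon entropy. The specific entropy
\[
s(\mu)=\lim_{\ell\to\infty}\ell^{-d}\Ent_\mu(\eta_{\Lambda_\ell})
\]
is affine and upper semicontinuous on $\M$. Tiling a large cube by translates of $\Lambda=\Lambda_\ell$ and using the chain rule, we get
\begin{equation}\label{ent}
\Ent_\mu(\eta_\Lambda\mid\eta_{\Lambda^c})\le\ell^ds(\mu)\le\Ent_\mu(\eta_\Lambda).
\end{equation}
The \emph{free energy} and its minimum at a given composition are
\[
F(\mu)=\int U\,d\mu-s(\mu),\qquad f(\rho)=\min_{\mu\in\M_\rho}F(\mu).
\]
We denote by $\G_\rho$ the nonempty set of measures at which this minimum is attained. We also put $E(\mu)=F(\mu)-\min_\M F$, so that $0\le E(\mu)\le C$.

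We use the variational principle \cite[Chapter~15]{G2}: the number $-\min_\M F$ is the pressure, and the minimizers of $F$ on $\M$ are exactly the translation-invariant Gibbs measures of $U$. It gives the following description of $\G_\rho$. After removing absent species we may assume that all $\rho_a>0$. Then the convex function $f$ has a subgradient $\lambda\in\R^S$ at $\rho$, and
\begin{equation}\label{vp}
\G_\rho=\{\nu\in\M_\rho\colon\ \nu\text{ is a Gibbs measure for the interaction }U(\eta)-\lambda_{\eta(0)}\}.
\end{equation}
Thus all elements of $\G_\rho$ have one and the same chemical potential $\lambda$.

\section{Properties of the stochastic process}\label{s:proc}

\subsection{Periodic approximation}\label{ss:per}
For large $N$ consider the same dynamics on the torus $\mathbb T_N=(\Z/N\Z)^d$. It is reversible with respect to $\pi_N=Z_N^{-1}e^{-H_N}$, where $H_N=\sum_{z\in\mathbb T_N}U\circ\tau_z$.

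Given $\mu\in\M$, restrict it to $\Lambda_N$, average over the translations of the torus, and mix the result with the uniform distribution, taken with weight $1/N$. Let $\alpha^N_t$ be the law at time $t$ of the periodic process with this initial law. It is strictly positive and translation invariant. The rates are bounded and local, so the joint law of finitely many spins at times $0$ and $t$ converges, as $N\to\infty$, to that of the infinite system.

Put $F^N(\alpha)=N^{-d}\big(\int H_N\,d\alpha-\Ent\alpha\big)$. Then
\begin{equation}\label{lims}
\limsup_{N\to\infty}F^N(\alpha_0^N)\le F(\mu),\qquad
\liminf_{N\to\infty}F^N(\alpha_t^N)\ge F(\mu_t).
\end{equation}
The first inequality follows from the concavity of entropy. For the second, cover the torus by $\lceil N/\ell\rceil^d$ translates of $\Lambda_\ell$, use subadditivity of entropy, and let $N\to\infty$ and then $\ell\to\infty$.

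Let $\mathcal H(\cdot|\cdot)$ denote relative entropy. Since $N^{-d}\log Z_N\to-\min_\M F$, we also have
\begin{equation}\label{rel}
\limsup_{N\to\infty}N^{-d}\mathcal H(\alpha_0^N|\pi_N)\le E(\mu).
\end{equation}
We will combine this with the entropy inequality $\int g\,d\alpha\le\mathcal H(\alpha|\pi)+\log\int e^g\,d\pi$.

\subsection{Dissipation of free energy}
For a finite signed measure $\alpha$ define $T_{xy}\alpha$ by
\begin{equation}\label{T}
\int g\,d(T_{xy}\alpha)=\int g(\eta^{xy})\,e^{-\Delta_{xy}H(\eta)}\,\alpha(d\eta).
\end{equation}
In the total variation norm we have $\norm{T_{xy}\alpha}\le A\norm\alpha$. Changes of energy add up, so a product of such operators depends only on the resulting permutation of sites. Let $e_1,\dots,e_d$ be the unit vectors, and for $\mu\in\M$ put
\[
I(\mu)=\sum_{i=1}^d\norm{T_{0e_i}\mu-\mu}^2 .
\]

\begin{lem}\label{l:diss}
There is $\kappa>0$ such that for all $\mu\in\M_\rho$ and $t\ge0$ we have $\mu_t\in\M_\rho$ and
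\[
F(\mu_t)+\kappa\int_0^tI(\mu_s)\,ds\le F(\mu).
\]
In particular, $F(\mu_t)$ is nonincreasing and $\int_0^\infty I(\mu_t)\,dt<\infty$.
\end{lem}

\begin{proof}
The composition is conserved on the torus, and hence in the limit. Write $\alpha=\alpha_t^N$. By \eqref{db} we have $c_b(\eta^b)\alpha(\eta^b)=c_b(\eta)\,T_b\alpha(\eta)$. Therefore
\[
N^d\frac d{dt}F^N(\alpha)=-\frac12\sum_b\sum_\eta c_b(\eta)\big(\alpha(\eta)-T_b\alpha(\eta)\big)\log\frac{\alpha(\eta)}{T_b\alpha(\eta)}.
\]
We use $(p-q)\log(p/q)\ge2(p-q)^2/(p+q)$, the Cauchy--Schwarz inequality and translation invariance. With $\kappa=\min_{b,\eta}c_b(\eta)/(1+A)$ this gives
\[
\frac d{dt}F^N(\alpha)\le-\kappa\sum_{i=1}^d\norm{T_{0e_i}\alpha-\alpha}^2 .
\]
Testing against local functions bounded by $1$, we see that the lower limit of the last sum is at least $I(\mu_t)$. It remains to integrate in time and to apply \eqref{lims} and Fatou's lemma.
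\end{proof}

\subsection{Exchanges at a large distance}
Pushing a particle along a line shifts all the spins on its way, and this may change the energy by a large amount. We avoid the problem by exchanging spins between sites with identical surroundings.

\begin{lem}\label{l:long}
For all $\mu\in\M$ and $x\ne y$ we have $\norm{T_{xy}\mu-\mu}\le C\,|x-y|\,I(\mu)^{1/2}$.
\end{lem}

\begin{proof}
For linear operators $T_1,\dots,T_k$ we have
\begin{equation}\label{tel}
\norm{T_1\cdots T_k\alpha-\alpha}\le\sum_{j=1}^k\norm{T_1\cdots T_{j-1}}\,\norm{T_j\alpha-\alpha}.
\end{equation}
If $|x-y|\le4r+2$, then the transposition of $x$ and $y$ is a product of a bounded number of nearest-neighbour transpositions, and the lemma follows from \eqref{tel}.

Otherwise let $n=\lfloor|x-y|/(2r+1)\rfloor$ and $z_j=x+\lfloor j(y-x)/n\rfloor$ for $0\le j\le n$, with the integer part taken in each coordinate. Then $z_0=x$, $z_n=y$, $|z_{j+1}-z_j|\le4r+2$, and $|z_i-z_j|>2r$ for $i\ne j$.

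The \emph{type} of $j$ in a configuration $\eta$ is the restriction of $\tau_{z_j}\eta$ to $\{z\colon0<|z|\le2r\}$. There are at most $|S|^{(4r+1)^d}$ types. Permuting the spins at $z_0,\dots,z_n$ does not change any type. No term $U\circ\tau_z$ involves two of these sites, so $\Delta_{z_iz_j}H=0$ whenever $i$ and $j$ have the same type.

Fix the types of $0,\dots,n$, and let $\alpha$ be the restriction of $\mu$ to the corresponding event. The operators $T_{z_iz_j}$ commute with this restriction. On measures carried by the event, $T_{z_iz_j}$ is an isometry if $i$ and $j$ have the same type. Put $\delta(i,j)=\norm{T_{z_iz_j}\alpha-\alpha}$. We claim that if $i<j$ and at most $k$ types occur strictly between $i$ and $j$, then
\begin{equation}\label{ind}
\delta(i,j)\le(2A^4)^k\sum_{l=i}^{j-1}\delta(l,l+1).
\end{equation}
This is clear if $j=i+1$, and in particular if $k=0$. For the induction step choose a type which occurs between $i$ and $j$, and let $i_1<\dots<i_p$ be all its positions there.

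Suppose that $p\ge2$. The transposition $(i_1\,i_p)$ is a product of the transpositions $(i_l\,i_{l+1})$, each used at most twice. They act as isometries, so \eqref{tel} gives $\delta(i_1,i_p)\le2\sum_l\delta(i_l,i_{l+1})$. Moreover,
\[
(i\,j)=(i\,i_1)(i_p\,j)(i_1\,i_p)(i_p\,j)(i\,i_1).
\]
If $p=1$, we use $(i\,j)=(i\,i_1)(i_1\,j)(i\,i_1)$ instead. In both cases \eqref{tel} yields
\[
\delta(i,j)\le2A^4\Big(\delta(i,i_1)+\sum_{l=1}^{p-1}\delta(i_l,i_{l+1})+\delta(i_p,j)\Big).
\]
Each interval on the right has at most $k-1$ types in its interior, and \eqref{ind} follows.

We now sum \eqref{ind}, with $i=0$ and $j=n$, over all choices of the types. This gives
\[
\norm{T_{xy}\mu-\mu}\le C\sum_{l=0}^{n-1}\norm{T_{z_lz_{l+1}}\mu-\mu}\le Cn\,I(\mu)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Local conservation of the mean}
For $L\ge2$ let $\varphi_L$ be the probability vector on $\Z^d$ proportional to $\prod_i(\min\{x_i,L-x_i\})^+$. It is supported in $\Lambda_L$ and satisfies
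\begin{equation}\label{phi}
\varphi_L\le CL^{-d},\qquad|\varphi_L(x+e_i)-\varphi_L(x)|\le CL^{-d-1}.
\end{equation}
We define the local composition by
\[
\rho_a^L(\eta)=\sum_x\varphi_L(x)\mathbf 1_{\{\eta(x)=a\}}.
\]
If $\mu\in\M_\rho$ is ergodic under translations, then \eqref{phi} and the mean ergodic theorem give
\begin{equation}\label{erg}
\lim_{L\to\infty}\int|\rho^L_a-\rho_a|\,d\mu=0 .
\end{equation}

\begin{lem}\label{l:mean}
If $\eta_0$ has law $\mu\in\M$, then for $a\in S$, $t\ge1$ and $L\ge2$,
\[
\E\big|\rho_a^L(\eta_t)-\rho_a^L(\eta_0)\big|\le\frac CL\sqrt{t\,\big(E(\mu)+L^{-d}\big)} .
\]
\end{lem}

\begin{proof}
We work on the torus with $N=kL$, at first under the stationary law $\pi_N$. For any function $G$, the variable
\[
\exp\Big(G(\eta_t)-G(\eta_0)-\int_0^t(e^{-G}\mathcal Le^G)(\eta_s)\,ds\Big)
\]
has mean $1$. Apply this to $-G$ and to the time-reversed process, which has the same law. We find that the mean is still $1$ when $e^{-G}\mathcal Le^G$ is replaced by $e^G\mathcal Le^{-G}$. The Cauchy--Schwarz inequality for the geometric mean of the two variables gives
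\begin{equation}\label{LZ}
\log\E_{\pi_N}e^{G(\eta_t)-G(\eta_0)}\le t\,\max_\eta\sum_bc_b(\eta)\big[\cosh\big(G(\eta^b)-G(\eta)\big)-1\big].
\end{equation}

Let $\gamma=L\sqrt{(E(\mu)+L^{-d})/t}$, so that $\gamma/L\le C$. For signs $\epsilon_j=\pm1$, $j\in\Lambda_k$, take
\[
G=\gamma L^d\sum_{j\in\Lambda_k}\epsilon_j\,\rho^L_a\circ\tau_{jL}.
\]
By \eqref{phi} we have $|G(\eta^b)-G(\eta)|\le C\gamma/L$. Hence the right-hand side of \eqref{LZ} is at most $CtN^d\gamma^2L^{-2}$. Put $Y_j=\rho_a^L(\tau_{jL}\eta_t)-\rho_a^L(\tau_{jL}\eta_0)$. Summing over the signs we obtain
\[
\log\E_{\pi_N}\exp\Big(\gamma L^d\sum_j|Y_j|\Big)\le k^d\log2+CtN^d\gamma^2L^{-2}\le CN^d\big(E(\mu)+L^{-d}\big).
\]
Now start the process from $\alpha^N_0$. The relative entropy of its path law with respect to the stationary one is $\mathcal H(\alpha_0^N|\pi_N)$. The entropy inequality and translation invariance give
\[
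\gamma N^d\,\E_{\alpha^N_0}|Y_0|\le\mathcal H(\alpha_0^N|\pi_N)+CN^d\big(E(\mu)+L^{-d}\big).
\]
Divide by $\gamma N^d$, let $k\to\infty$ and use \eqref{rel}.
\end{proof}

\section{Random mating of blocks}\label{s:mating}

\subsection{Traits and populations}
Fix $\ell$ and let $\Lambda=\Lambda_\ell$. Let $\partial\Lambda$ be the set of sites outside $\Lambda$ at distance at most $2r$ from it. A \emph{trait} is a pair $\xi=(\sigma,\zeta)$ which consists of an interior $\sigma\in S^\Lambda$ and a frame $\zeta\in S^{\partial\Lambda}$. A configuration $\eta$ has the trait $\xi(\eta)=(\eta_\Lambda,\eta_{\partial\Lambda})$. The energy
\[
h(\xi(\eta))=\sum_{\operatorname{dist}(z,\Lambda)\le r}U(\tau_z\eta)
\]
depends only on this trait. Let $\chi(\sigma)$ be the vector whose coordinate $\chi_a(\sigma)$ is the fraction of sites of $\Lambda$ occupied by the species $a$.

The \emph{canonical law} with a given frame $\zeta$ and a given value of $\chi$ is the distribution proportional to $e^{-h(\cdot,\zeta)}$ on the interiors with that value of $\chi$. For $\xi=(\sigma,\zeta)$, let $s_\ell(\xi)$ be the entropy of the canonical law determined by $\zeta$ and $\chi(\sigma)$.

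A \emph{population} is a probability vector $m$ on the finite set of traits. We write $\langle m,g\rangle=\sum_\xi m(\xi)g(\xi)$. The \emph{mean} of $m$ is $\langle m,\chi\rangle$, and $m_\partial$ denotes the law of the frame. The free energy of a population is
\[
F_\ell(m)=\langle m,h\rangle-\Ent_m(\sigma\mid\zeta).
\]

\subsection{The mating operator}
Two individuals with traits $\xi$ and $\xi'$ mate as follows. They keep their frames and pool their particles. A new pair of interiors is then drawn from all arrangements of these particles, with probability proportional to the product of the weights $e^{-h}$. The offspring is one of the two new individuals, chosen at random. Its law $K(\xi,\xi',\cdot)$ is symmetric in the parents and satisfies
\[
\langle K(\xi,\xi',\cdot),\chi\rangle=\frac{\chi(\sigma)+\chi(\sigma')}2 .
\]
This is the condition imposed on the offspring distribution in \cite{RZ}. It implies that the operator $\mathcal Pm=\sum_{\xi,\xi'}K(\xi,\xi',\cdot)\,m(\xi)\,m(\xi')$ preserves the mean.

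We call $m$ an \emph{equilibrium population} if the redistribution of particles preserves $m\otimes m$. In that case $\mathcal Pm=m$. Exchanges between the two interiors generate all permutations of their sites. Hence $m$ is an equilibrium population if and only if the function $g=me^h$ satisfies
\begin{equation}\label{bal}
g(\xi)g(\xi')=g(\tilde\xi)g(\tilde\xi')
\end{equation}
whenever $(\tilde\xi,\tilde\xi')$ is obtained from $(\xi,\xi')$ by exchanging a spin of $\sigma$ with a spin of $\sigma'$.

\subsection{Equilibria with a given mean}

\begin{pr}\label{p:eq}
Let $m$ be an equilibrium population with mean $\rho$. Then $m$ is the only minimizer of $F_\ell$ among the populations with mean $\rho$ and frame law $m_\partial$. In particular, it is determined by $\rho$ and $m_\partial$. Moreover,
\begin{equation}\label{eqb}
\langle m,h-s_\ell\rangle\le\ell^df(\rho)+C\ell^{d-1}+|S|\log(\ell^d+1).
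\end{equation}
\end{pr}

\begin{proof}
Let $S'=\{a\colon\rho_a>0\}$. These are exactly the species which occur in the interiors of traits with $g>0$. Write $\xi^{x\to a}$ for the trait $\xi$ with the spin at $x\in\Lambda$ replaced by $a$.

Take $a,a'\in S'$, and fix $\xi'$ and $x'$ such that $g(\xi')>0$ and $\sigma'(x')=a'$. If $g(\xi)>0$ and $\sigma(x)=a$, then \eqref{bal} gives
\[
g(\xi^{x\to a'})\,g\big((\xi')^{x'\to a}\big)=g(\xi)g(\xi')>0 .
\]
Hence $g(\xi^{x\to a'})=R(a,a')g(\xi)$, where $R(a,a')>0$ depends neither on $\xi$ nor on $x$. Changing one spin at a time, we see that $g(\cdot,\zeta)>0$ on $(S')^\Lambda$ whenever $m_\partial(\zeta)>0$. Fix $a_0\in S'$ and put $\lambda_a=\log R(a_0,a)$. Starting from the interior filled with $a_0$, we find for such $\zeta$ that
\begin{equation}\label{gc}
m(\sigma\mid\zeta)=\exp\Big(\psi(\zeta)-h(\sigma,\zeta)+\ell^d\sum_{a\in S'}\lambda_a\chi_a(\sigma)\Big),\qquad\sigma\in(S')^\Lambda,
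\end{equation}
with a normalizing constant $\psi(\zeta)$.

Let $m'$ have mean $\rho$ and frame law $m_\partial$. Its support is contained in that of $m$, and by \eqref{gc},
\[
F_\ell(m')-\mathcal H(m'|m)=\sum_\zeta m_\partial(\zeta)\psi(\zeta)+\ell^d\sum_{a\in S'}\lambda_a\rho_a .
\]
The right-hand side does not depend on $m'$, so it equals $F_\ell(m)$. This proves the first assertion.

Now choose $\nu\in\G_\rho$, and let $m'$ be the product of $m_\partial$ and the restriction of $\nu$ to $\Lambda$. At most $C\ell^{d-1}$ terms of $h$ involve the frame. By \eqref{ent},
\[
F_\ell(m)\le F_\ell(m')\le\ell^d\int U\,d\nu+C\ell^{d-1}-\Ent_\nu(\eta_\Lambda)\le\ell^df(\rho)+C\ell^{d-1}.
\]
By \eqref{gc}, the law of $\sigma$ under $m$ given $\zeta$ and $\chi$ is canonical. Therefore
\[
\Ent_m(\sigma\mid\zeta)=\langle m,s_\ell\rangle+\Ent_m(\chi\mid\zeta).
\]
Since $\chi$ takes at most $(\ell^d+1)^{|S|}$ values, we obtain \eqref{eqb}.
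\end{proof}

\section{Asymptotic stability}\label{s:as}

\subsection{General remarks}
The $\omega$-\emph{limit set} $\omega(\mu)$ consists of the weak limit points of $\mu_t$ as $t\to\infty$. If $\mu\in\M_\rho$, it is a nonempty subset of $\M_\rho$. The next example shows why the vanishing of $I$ is not enough to identify it, even though all $\mu_t$ may be ergodic.

\begin{example}
Let $S=\{0,1\}$ and $U=0$. Divide $\Z^d$ into cubes of side $L$ by a uniformly shifted grid. In each cube choose the density $1/4$ or $3/4$ by an independent fair coin, and fill the cube with independent spins of that density. The resulting measure is ergodic, has density $1/2$, and satisfies $I\le CL^{-2}$. As $L\to\infty$ it converges to a nontrivial mixture of two Bernoulli measures. This mixture is stationary, but it does not minimize the free energy at density $1/2$.
\end{example}

We have to show that the dynamics cannot build such a patchwork. By Lemma~\ref{l:mean}, patches present at time $t$ cannot be much larger than $\sqrt t$. Patches of that size would dissipate free energy at a rate of order $1/t$, which is not integrable. The proof below makes this precise.

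\subsection{Theorem on asymptotic stability}

\begin{thm}\label{t:main}
Consider Kawasaki dynamics on $\Z^d$ with an arbitrary finite-range interaction and with strictly positive local rates satisfying \eqref{db}. Let $\mu\in\M_\rho$ be ergodic under translations. Then
\[
\lim_{t\to\infty}F(\mu_t)=f(\rho)\qquad\text{and}\qquad\omega(\mu)\subset\G_\rho .
\]
If $\G_\rho$ consists of a single measure $\nu_\rho$, then $\mu_t\to\nu_\rho$ weakly and $s(\mu_t)\to s(\nu_\rho)$.
\end{thm}

The proof needs two lemmas. Fix $\mu$ as in the theorem. Since $I(\mu_t)$ is integrable, there are times $t_n\to\infty$ with $t_nI(\mu_{t_n})\to0$. We can therefore choose integers $L_n$ such that
\begin{equation}\label{scales}
\frac{\sqrt{t_n}}{L_n}\to0\qquad\text{and}\qquad L_n\,I(\mu_{t_n})^{1/2}\to0 .
\end{equation}
Fix the block size $\ell$ and define the empirical population
\[
M_n(\eta)=\sum_x\varphi_{L_n}(x)\,\delta_{\xi(\tau_x\eta)} .
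\]
We regard it as a random variable on $(\Omega,\mu_{t_n})$ with values in a compact simplex.

\begin{lem}\label{l:pop}
Every subsequential limit in law of $M_n$ is almost surely an equilibrium population with mean $\rho$.
\end{lem}

\begin{proof}
We have $\langle M_n,\chi_a\rangle=\ell^{-d}\sum_{v\in\Lambda}\rho_a^{L_n}\circ\tau_v$. By translation invariance and Lemma~\ref{l:mean},
\[
\int\big|\langle M_n,\chi_a\rangle-\rho_a\big|\,d\mu_{t_n}\le\int|\rho_a^{L_n}-\rho_a|\,d\mu+\frac{C\sqrt{t_n}}{L_n}.
\]
This tends to $0$ by \eqref{erg} and \eqref{scales}.

Next fix traits $\xi,\xi'$ and sites $v,v'\in\Lambda$. Let $\tilde\xi,\tilde\xi'$ be obtained by exchanging $\sigma(v)$ and $\sigma'(v')$. Put $w=e^{h(\xi)+h(\xi')}$, $\tilde w=e^{h(\tilde\xi)+h(\tilde\xi')}$, and
\[
D(m)=w\,m(\xi)m(\xi')-\tilde w\,m(\tilde\xi)m(\tilde\xi'),\qquad W=D\circ M_n .
\]
Condition \eqref{bal} says that these finitely many continuous functions $D$ vanish at $m$. It is thus enough to prove that $\int W^2\,d\mu_{t_n}\to0$.

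We have $|W|\le C_\ell$. An exchange of two spins affects at most $2(\ell+4r)^d$ of the traits $\xi(\tau_x\eta)$. By \eqref{phi} it changes $W$ by at most $C_\ell L_n^{-d}$. For $x,x'\in\Lambda_{L_n}$ define the events
\[
B_{xx'}=\{\xi(\tau_x\eta)=\xi,\ \xi(\tau_{x'}\eta)=\xi'\},\qquad
\tilde B_{xx'}=\{\xi(\tau_x\eta)=\tilde\xi,\ \xi(\tau_{x'}\eta)=\tilde\xi'\}.
\]
Then
\begin{equation}\label{W2}
\int W^2\,d\mu_{t_n}=\sum_{x,x'}\varphi_{L_n}(x)\varphi_{L_n}(x')\Big(w\int_{B_{xx'}}W\,d\mu_{t_n}-\tilde w\int_{\tilde B_{xx'}}W\,d\mu_{t_n}\Big).
\end{equation}
The pairs with $|x-x'|\le\ell+4r$ contribute at most $C_\ell L_n^{-d}$.

For any other pair, the two blocks together with their frames are disjoint. Put $y=x+v$ and $y'=x'+v'$. The map $\eta\mapsto\eta^{yy'}$ sends $B_{xx'}$ onto $\tilde B_{xx'}$, and $e^{-\Delta_{yy'}H}=w/\tilde w$ on $B_{xx'}$. By \eqref{T},
\[
\tilde w\int_{\tilde B_{xx'}}W\,d(T_{yy'}\mu_{t_n})=w\int_{B_{xx'}}W(\eta^{yy'})\,\mu_{t_n}(d\eta).
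\]
Hence the absolute value of the bracket in \eqref{W2} is at most
\[
C_\ell\big(L_n^{-d}+\norm{T_{yy'}\mu_{t_n}-\mu_{t_n}}\big)\le C_\ell\big(L_n^{-d}+L_n\,I(\mu_{t_n})^{1/2}\big),
\]
where we used Lemma~\ref{l:long}. This tends to $0$ by \eqref{scales}, uniformly in $x$ and $x'$.
\end{proof}

Weak convergence gives only an upper bound on the specific entropy. The lower bound comes from the next lemma.

\begin{lem}\label{l:ent}
As $n\to\infty$,
\[
\Ent_{\mu_{t_n}}(\eta_\Lambda\mid\eta_{\Lambda^c})\ge\int s_\ell(\xi(\eta))\,\mu_{t_n}(d\eta)-o(1).
\]
\end{lem}

\begin{proof}
For a probability vector $p$ on $S^\Lambda$ and a frame $\zeta$ put
\begin{align*}
J(p,\zeta)&=\sum_{x\ne y\in\Lambda}\ \sum_\sigma\big|p(\sigma^{xy})e^{h(\sigma^{xy},\zeta)-h(\sigma,\zeta)}-p(\sigma)\big|,\\
Q(p,\zeta)&=\sum_\sigma p(\sigma)s_\ell(\sigma,\zeta)-\Ent p .
\end{align*}
Both functions are continuous on a compact set. If $J=0$, then $pe^{h(\cdot,\zeta)}$ is invariant under permutations of the sites. In that case $p$ is a mixture of canonical laws, and $Q\le0$ by concavity of entropy. Thus, for every $\varepsilon>0$, the function $J$ is bounded away from $0$ on the compact set $\{Q\ge\varepsilon\}$. Consequently $Q\le\varepsilon+C_{\ell,\varepsilon}J$.

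Take for $p$ the conditional law of $\eta_\Lambda$ given $\eta_{\Lambda^c}$ under $\mu_{t_n}$, put $\zeta=\eta_{\partial\Lambda}$, and integrate. The integral of $J$ equals $\sum_{x\ne y\in\Lambda}\norm{T_{xy}\mu_{t_n}-\mu_{t_n}}$, which tends to $0$ by Lemma~\ref{l:long}. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:diss} the limit $F_\infty=\lim_{t\to\infty}F(\mu_t)$ exists, and $F_\infty\ge f(\rho)$. Fix $\ell$. For every $\nu\in\M$ we have $\int h(\xi(\eta))\,\nu(d\eta)=(\ell+2r)^d\int U\,d\nu$. Hence \eqref{ent}, Lemma~\ref{l:ent} and translation invariance give
\begin{align*}
\ell^dF(\mu_{t_n})&\le\int(h-s_\ell)(\xi(\eta))\,\mu_{t_n}(d\eta)+C\ell^{d-1}+o(1)\\
&=\int\langle M_n,h-s_\ell\rangle\,d\mu_{t_n}+C\ell^{d-1}+o(1).
\end{align*}
Pass to a subsequence along which $M_n$ converges in law. By Lemma~\ref{l:pop} and Proposition~\ref{p:eq},
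\[
\ell^dF_\infty\le\ell^df(\rho)+C\ell^{d-1}+|S|\log(\ell^d+1).
\]
Letting $\ell\to\infty$ we get $F_\infty=f(\rho)$.

If $\nu\in\omega(\mu)$, then $\nu\in\M_\rho$, and $F(\nu)\le f(\rho)$ by lower semicontinuity. Thus $\nu\in\G_\rho$. If $\G_\rho=\{\nu_\rho\}$, then $\mu_t\to\nu_\rho$ by compactness. The entropies converge because the energies and the free energies do.
\end{proof}

\begin{col}\label{c:all}
Suppose that $\G_\rho=\{\nu_\rho\}$ for every $\rho$. Then for every $\mu\in\M$,
\[
\mu_t\to\int\nu_{\rho(\eta)}\,\mu(d\eta)\quad\text{weakly},
\]
where $\rho(\eta)$ is the vector of spatial frequencies of the species in $\eta$. The assumption holds for every interaction if $d=1$, and in every dimension if $\sup|U|$ is smaller than a constant depending on $d$ and $r$.
\end{col}

\begin{proof}
Apply Theorem~\ref{t:main} to the ergodic components of $\mu$ and use dominated convergence. In the two cases mentioned, the Gibbs measure is unique for every chemical potential \cite[Chapter~8]{G2}; note that Dobrushin's high-temperature criterion does not involve the one-site potential. So \eqref{vp} applies.
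\end{proof}

\subsection{Examples}
We now apply the theorem to two models with phase transitions.

\begin{example}\label{e:ising}
The Ising ferromagnet has $S=\{-1,1\}$ and $U(\eta)=-\beta\sum_i\eta(0)\eta(e_i)$, $\beta\ge0$. The composition is described by the magnetization $u=\int\eta(0)\,d\mu$, and the chemical potential is an external field. In a nonzero field the Gibbs measure is unique \cite[Chapter~3]{FV}. In zero field, every translation-invariant Gibbs measure is a mixture of the plus and minus states $\nu^\pm$ \cite{Bo,Ra}. These have magnetizations $\pm u^*(\beta)$, and they coincide if $u^*(\beta)=0$.

By \eqref{vp}, every set $\G_\rho$ is therefore a singleton. Thus \emph{in every dimension and at every temperature, $\mu_t$ converges for every $\mu\in\M$}. If $\mu$ is ergodic and $u^*\le|u|<1$, the limit is the pure Gibbs state with magnetization $u$. If $\mu$ is ergodic and $|u|<u^*$, then
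\[
\lim_{t\to\infty}\mu_t=\frac{u^*+u}{2u^*}\,\nu^++\frac{u^*-u}{2u^*}\,\nu^- .
\]
This is the lever rule. It applies in particular to independent initial spins.
\end{example}

\begin{example}
The planar Potts model has $d=2$, $S=\{1,\dots,q\}$ and $U(\eta)=-\beta\sum_i\mathbf 1_{\{\eta(0)=\eta(e_i)\}}$. Below the critical temperature every Gibbs measure is a mixture of the $q$ ordered phases $\nu^1,\dots,\nu^q$ \cite{CDIV}. Their compositions are $\rho^j_a=\theta\mathbf 1_{\{a=j\}}+(1-\theta)/q$ with $\theta>0$, so they are affinely independent. Let $\mu$ be ergodic with composition $\rho=\sum_jp_j\rho^j$, where $p$ is a probability vector. The measure $\sum_jp_j\nu^j$ is the only minimizer of $F$ on $\M$ with this composition. Hence $\mu_t\to\sum_jp_j\nu^j$.
\end{example}

\subsection{Speed of phase separation}
In the coexistence region the excess free energy is thought to be carried by interfaces, and so to be inversely proportional to the size of the domains. The Lifshitz--Slyozov law predicts that this size grows like $t^{1/3}$. The following theorem gives one side of the prediction in terms of the free energy.

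\begin{thm}\label{t:coars}
Consider the Ising model with $d\ge2$, and let $|u|<1$. There is $\beta_0=\beta_0(d,u)$ such that for every $\beta\ge\beta_0$ and every ergodic $\mu\in\M_\rho$ with magnetization $u$,
\[
\limsup_{t\to\infty}\ t^{1/3}\big(F(\mu_t)-f(\rho)\big)\ge c,
\]
where $c>0$ does not depend on $\mu$.
\end{thm}

\begin{proof}
For large $\beta$ we have $|u|<u^*(\beta)$, so that $F(\mu_t)-f(\rho)=E(\mu_t)$. Put $u^L(\eta)=\sum_x\varphi_L(x)\eta(x)$ and $B_L=\{|u^L|\le(1+|u|)/2\}$. We first show that, for large $\beta$, there is $c_1>0$ such that for all large $L$ and all $\nu\in\M$,
\begin{equation}\label{surf}
c_1\,\nu(B_L)\le L\,E(\nu)+L^{1-d}\log2 .
\end{equation}
By \eqref{phi} there is $\varepsilon=\varepsilon(d,u)>0$ such that $B_L$ cannot occur if at least $(1-\varepsilon)L^d$ sites of $\Lambda_L$ have the same spin. We use the following theorem of Deuschel and Pisztora \cite{DP}. For site percolation with parameter sufficiently close to $1$, there is $c_1>0$ such that, for large $L$, the cube $\Lambda_L$ contains an open connected set of at least $(1-\varepsilon)L^d$ sites with probability at least $1-\exp(-c_1L^{d-1})$.

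In the random-cluster representation of $\pi_N$, the spins are constant on open clusters, and the open bonds dominate independent bond percolation with parameter $\tanh\beta$ \cite[Chapters~1 and~3]{Gr}. Call a site open if its $d$ bonds in the positive directions are open in this independent percolation. We obtain independent site percolation with parameter $(\tanh\beta)^d$, and the spins are constant on its clusters.

Let $N=kL$ and $X=\sum_{j\in\Lambda_k}\mathbf 1_{B_L}\circ\tau_{jL}$. For large $\beta$, the law of $X$ under $\pi_N$ is thus dominated by the binomial law with parameters $k^d$ and $\exp(-c_1L^{d-1})$. Hence
\[
\int\exp(c_1L^{d-1}X)\,d\pi_N\le2^{k^d}.
\]
Let $\alpha_0^N$ be the periodic approximation of $\nu$. The entropy inequality gives
\[
c_1L^{d-1}k^d\,\alpha_0^N(B_L)\le\mathcal H(\alpha_0^N|\pi_N)+k^d\log2 .
\]
Letting $k\to\infty$ and using \eqref{rel}, we obtain \eqref{surf}.

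Now suppose that $E(\mu_s)\le\delta s^{-1/3}$ for all $s\ge s_0$, where $\delta>0$ and $s_0\ge1$. Take $t=2^ns_0$ and $L=\lceil\delta^{1/4}t^{1/3}\rceil$, and let $n\to\infty$. We apply Lemma~\ref{l:mean} on $[0,s_0]$ and on each interval $[2^js_0,2^{j+1}s_0]$, $0\le j<n$. Together with \eqref{erg} this gives
\[
\int|u^L-u|\,d\mu_t\le\frac CL\big(\delta^{1/2}t^{1/3}+t^{1/2}L^{-d/2}\big)+o(1)\le C\delta^{1/4}+o(1),
\]
since $d\ge2$. If $\delta$ is below a threshold which does not depend on $\mu$, then Markov's inequality gives $\mu_t(B_L)\ge1/2$ for large $n$. Then \eqref{surf} yields $c_1/2\le\delta^{5/4}+o(1)$. This is impossible for small $\delta$.
\end{proof}

\section{Conclusion}
We have shown that, from an ergodic initial state, reversible Kawasaki dynamics dissipates all the free energy that the conservation law allows. The reason is that, at suitable times, the blocks in a region slightly larger than the diffusive scale form a randomly mating population which remembers its mean. For the Ising ferromagnet this determines the limit of every translation-invariant initial law.

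Several questions are left open. If $\G_\rho$ has more than one element, Theorem~\ref{t:main} places the $\omega$-limit set inside $\G_\rho$, but does not show that it is a single point. The theorem gives no rate of convergence, and it would be interesting to find one for independent initial spins. At low temperature the natural aim is an upper bound matching Theorem~\ref{t:coars}. That theorem should also hold in the whole coexistence region, and with the lower limit in place of the upper one. Finally, we used the strict positivity of the rates in Lemma~\ref{l:diss} and the finite range of the interaction in Lemma~\ref{l:long}. Kinetically constrained gases and long-range interactions need new arguments at these two places.

\end{document}
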